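# Detecting Induced 4-Cycles Faster than Current Matrix Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that detects an induced 4-cycle in an $n$-vertex graph in $\tilde O(n^{11/5})$ time. The previous best algorithm takes $\tilde O(n^\omega)$ time [Vassilevska Williams, Wang, Williams, Yu, SODA 2015], and the best known bound on the matrix multiplication exponent is $\omega\le 9/4$. Ours is the first algorithm for this problem that is faster than the best known algorithms for square matrix multiplication and triangle detection.

The key insight is that a graph with no induced 4-cycle can be taken apart one clique at a time, so that on average each removed clique has few neighbors. We find such a sequence in $n^{2+o(1)}$ time by letting a small random sample reveal the cliques. We then test for induced 4-cycles along the sequence.

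The main technical ingredient is an extremal lemma. It bounds how often the cliques of such a graph can cut across a fixed partition into cliques.

## 1 Introduction

Deciding whether a graph contains a fixed pattern as an induced subgraph is a basic algorithmic task, and triangle detection is the yardstick for its complexity. Almost every pattern is known either to be detectable in $O(n^2)$ time or to be at least as hard as a triangle. The only exceptions are the 4-cycle and its complement [DV22, AAF26].

The fastest known algorithm for induced 4-cycles takes $\tilde O(n^\omega)$ time [VWWY15], which matches triangle detection. With the recent bound $\omega\le 9/4$ [Ope26], this is $n^{9/4+o(1)}$. Eschen, Hoàng, Spinrad and Sritharan [EHSS11] asked for either an algorithm that beats matrix multiplication or a reduction from triangle detection. Abboud, Akmal and Fischer [AAF26] resolved the combinatorial version of this question with an $\tilde O(n^{17/6})$-time algorithm, which is still much slower than fast matrix multiplication. This leaves the general version:

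> *Can an induced 4-cycle be detected faster than we know how to multiply two $n\times n$ matrices?*

We show that it can. Our use of random sampling draws on the work of Censor-Hillel, Even, Vassilevska Williams and Wallheimer [CEVW26] on induced diamonds, which splits the problem by clique size. Large cliques are revealed by a small random sample, and the work spent on them is bounded by counting short cycles in an incidence graph of cliques. When cliques are small, a Turán-type bound takes over. They use this to speed up detection when the pattern is abundant or touches a large clique. We obtain a worst-case bound for a different pattern.

### 1.1 Our Contribution

**Theorem 1.1 (Main).** *There is a randomized $\tilde O(n^{11/5})$-time algorithm that, given an $n$-vertex graph, w.h.p. finds an induced 4-cycle or correctly reports that none exists.*

Consequently, an $\tilde O(n^{11/5})$-time reduction from triangle detection to induced 4-cycle detection on $O(n)$ vertices would improve the best known bound for triangles. The theorem does not reach quadratic time. It beats $n^\omega$ itself only if $\omega>11/5$.

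Call a graph *$C_4$-free* if it has no induced 4-cycle. The *boundary* of a clique is the set of vertices outside it that have a neighbor in it. A *peeling sequence* of $G$ is an ordered partition $(Z_1,\dots,Z_q)$ of $V(G)$ into cliques, together with an index $h\in\{0,\dots,q\}$. Let $G_i=G[Z_i\cup\dots\cup Z_q]$, let $\Delta_i$ be the maximum degree of $G_i$, and let $B_i$ be the boundary of $Z_i$ in $G_i$. The sequence is *cheap* if:

- **(P1)** $\sum_i |B_i|\,\Delta_i=\tilde O(n^{2.2})$;
- **(P2)** $\sum_{i\le h}|B_i|=\tilde O(n^{1.55})$;
- **(P3)** $G_{h+1}$ has $O(n^{2.2})$ triangles.

Our structural result is the following.

**Theorem 1.2 (Peeling).** *There is a randomized algorithm that, given a $C_4$-free graph, w.h.p. finds a cheap peeling sequence in $n^{2+o(1)}$ time.*

The second result uses the sequence for detection.

**Theorem 1.3 (Detection).** *There is a randomized algorithm that, given any graph and any peeling sequence of it, decides w.h.p. whether the graph is $C_4$-free. On a cheap sequence it runs in $\tilde O(n^{2.2})$ time.*

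**Proof of Theorem 1.1 using Theorems 1.2 and 1.3.** Run the first algorithm, check in $O(n^2)$ time that its output is a peeling sequence, and run the second algorithm on that sequence. If the check fails, or either algorithm exceeds its stated time bound, answer that there is an induced 4-cycle. On a $C_4$-free graph this happens only with polynomially small probability. Otherwise, return the answer of the second algorithm.

To find a cycle, split the vertices into five nearly equal groups. Some four of them contain the cycle, so test the five unions of four groups and recurse on a positive one. The running times form a geometric series. ∎

### 1.2 Technical Overview

Two approaches to the problem are known.

(a) **Counting modulo 3.** Given the number of common neighbors of every pair, one can count induced 4-cycles modulo 3 [KKM00]. Random subsampling turns this into detection [VWWY15].

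(b) **Clique decomposition.** A $C_4$-free graph of average degree $d$ has a clique of size $\Omega(d^2/n)$ [GHS02]. The algorithm of [AAF26] partitions the graph into cliques and uses the fact that adjacent vertices have nested neighborhoods in each clique.

**A first attempt.** If the maximum degree $\Delta$ is at most $n^{0.6}$, we can run (a) by listing all two-edge paths. If it is larger, we would like to use (b) to process a whole clique at once, paying $\Delta$ for each vertex of its boundary. Two obstacles arise.

**Challenge 1.** A large clique need not have a small boundary. If each neighbor sees only one of its vertices, treating the clique as a unit saves nothing.

**Challenge 2.** The counts that (a) needs are hard to compute. A clique and an independent set, joined by arbitrary edges, form a $C_4$-free graph. Counting the common neighbors of all its edges is a general matrix product.

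**Our approach: cliques revealed by a pivot.** Sample $\tilde O(n/\Delta)$ *pivots*, so that every high-degree vertex is adjacent to a suitable one. Partition the vertices assigned to a pivot $u$ into cliques, roughly largest first. A non-neighbor $v$ of $u$ sees a clique inside $N(u)$. If it lies on many boundaries, this clique cuts across many parts.

We show that this cannot happen too often. In [CEVW26], one short cycle in the incidence graph of cliques exposes a diamond. Here a single short cycle is harmless, but many of them force a clique larger than the partition allows. The total boundary size is then $\tilde O(n^{2.5}/\Delta^{1.5})$. This gives a cost of $\tilde O(n^2\sqrt{n/\Delta})$, which meets $n\Delta^2$ at $\Delta=n^{0.6}$.

For Challenge 2, we never compute the hard counts individually. We write their weighted sum over edges as a sum over all pairs minus a sum over non-edges. The first needs only sorting, and the second needs one rectangular matrix product.

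### 1.3 Related Work

The closest work is [VWWY15], [AAF26] and [CEVW26], discussed above. The algorithm of [AAF26] is deterministic and combinatorial, and ours is neither. Partitions of $C_4$-free graphs into cliques with nested neighborhoods also appear in property testing [GS19].

We borrow several tools. Lemma 4.1 is an ordered version of the identity of Kloks, Kratsch and Müller [KKM00], and the subsampling step is from [VWWY15]. Lemma 2.2 is a constructive form of the theorem of Gyárfás, Hubenko and Solymosi [GHS02]; another such form appears in [AAF26]. Lemma 2.3 adapts the container method of Kleitman and Winston [KW82]. We also use Freivalds' test [Fre79] and Matoušek's bucketing for dominance products [Mat91].

### Roadmap

Section 2 collects preliminaries. Section 3 proves Theorem 1.2, and Section 4 proves Theorem 1.3. Appendix A contains two deferred proofs.

## 2 Preliminaries

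We assume that $n$ exceeds a sufficiently large constant. Logarithms are base 2, and $L=\lfloor\log n\rfloor+1$. The notation $\tilde O$ hides powers of $L$. "W.h.p." means with probability at least $1-n^{-c}$ for any desired constant $c$.

**Graph Theory Notation.** We write $N(v)$ and $N[v]$ for the open and closed neighborhoods of $v$, and $N_Z(v)=N(v)\cap Z$. Two sets are *nested* if one contains the other. A graph is *$d$-degenerate* if its vertices can be ordered so that each has at most $d$ later neighbors.

**Observation 2.1.** *In a $C_4$-free graph:*

(a) *the common neighbors of two distinct non-adjacent vertices form a clique;*

(b) *if $Z$ is a clique and $b,c\notin Z$ are adjacent, then $N_Z(b)$ and $N_Z(c)$ are nested.*

Indeed, a violation of either statement exhibits an induced 4-cycle. The next two lemmas are proved in Appendix A.

**Lemma 2.2.** *A $C_4$-free graph with $D$ vertices and minimum degree $\delta\ge1$ has a clique of size at least $\delta^2/(8D)$, which can be found in $O(D^2)$ time. Hence a $C_4$-free graph with at most $D$ vertices and clique number at most $s$ is $\sqrt{8Ds}$-degenerate.*

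**Lemma 2.3 (Halving the clique number).** *Let $H$ be a $C_4$-free graph with $D\le n$ vertices and clique number at most $s$. In $D^2n^{o(1)}$ time we can w.h.p. find disjoint cliques, each of size at least $s/2^{12}$, whose removal leaves clique number at most $s/2$.*

**Matrix Multiplication.** Let $\omega(1,\kappa,1)$ be the exponent of multiplying an $n\times n^\kappa$ matrix by an $n^\kappa\times n$ matrix.

**Theorem 2.4 ([Uzn26]; see [ABZ26] for arbitrary fields).** *Over every field, $\omega(1,\kappa,1)\le 1+\kappa+1/(4\kappa)$ for $\kappa\ge1/2$.*

We use only the consequence $\omega(1,0.9,1)<2.18$ over $\mathbb F_3$.

## 3 Finding a Cheap Peeling Sequence

This section proves Theorem 1.2. Throughout it, all graphs are $C_4$-free. The sequence is built by repeating the following step.

**Lemma 3.1 (Halving the degree).** *Let $H$ have at most $n$ vertices and maximum degree at most $\Delta$, where $n^{0.6}\le\Delta\le n$. In $n^{2+o(1)}$ time we can w.h.p. find a sequence of disjoint cliques whose removal leaves maximum degree at most $\Delta/2$. When they are removed in order, their boundaries have total size $\tilde O(n^{2.5}/\Delta^{1.5})$.*

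**Proof of Theorem 1.2 using Lemma 3.1.** We list the cliques in the order in which the following algorithm removes them.

> **Algorithm Peel$(G)$.** Set $\Delta=n$.
> 1. While $\Delta>n^{0.65}$, apply Lemma 3.1 and halve $\Delta$.
> 2. Set $s=n$. While $s>n^{0.45}$, apply Lemma 2.3 and halve $s$. Let $h$ be the number of cliques removed so far.
> 3. While $\Delta>n^{0.6}$, apply Lemma 3.1 and halve $\Delta$.
> 4. Remove the remaining vertices as singletons.

There are $O(\log n)$ calls, so the running time is $n^{2+o(1)}$. Step 2 removes $O(n^{0.55})$ cliques, whose boundaries have total size $O(n^{1.55})$.

For (P1), each call to Lemma 3.1 contributes $\tilde O(n^{2.5}/\Delta^{0.5})=\tilde O(n^{2.2})$. Step 2 contributes $O(n^{1.55}\cdot n^{0.65})$, and Step 4 contributes at most $n\cdot n^{1.2}$.

For (P2), Step 1 contributes $\tilde O(n^{2.5-0.975})=\tilde O(n^{1.525})$, and Step 2 contributes $O(n^{1.55})$.

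For (P3), each neighborhood in $G_{h+1}$ has at most $n^{0.65}$ vertices and clique number at most $n^{0.45}$. By Lemma 2.2 it is $O(n^{0.55})$-degenerate, so it spans $O(n^{1.2})$ edges. ∎

### 3.1 Halving the Maximum Degree

In a graph of maximum degree at most $\Delta$, we say that $u$ *reveals* $w$ if $w\in N(u)$ and $w$ has at least $\Delta/4$ neighbors outside $N[u]$.

**Lemma 3.2 (One pivot).** *Let $H$ have at most $n$ vertices and maximum degree at most $\Delta\le n$. Suppose that $u$ reveals every vertex of a set $W$. In $|W|\,n^{1+o(1)}$ time we can w.h.p. partition $W$ into cliques whose boundaries in $H$ have total size $\tilde O(n\sqrt{n/\Delta})$.*

**Proof of Lemma 3.1 using Lemma 3.2.** The clique number is at most $2\Delta$. Fourteen applications of Lemma 2.3 reduce it to at most $\Delta/2^{13}$. They remove $O(n/\Delta)$ cliques, whose boundaries have total size $O(n^2/\Delta)$. Let $H'$ be the remaining graph. All neighborhoods below are taken in $H'$.

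Let $w$ have degree greater than $\Delta/2$. By Lemma 2.2, $H'[N(w)]$ is $(\Delta/32)$-degenerate, so its average degree is at most $\Delta/16$. Hence at least half of the vertices $u\in N(w)$ have at most $\Delta/8$ common neighbors with $w$. Each of them reveals $w$, because $\Delta/2-\Delta/8-1\ge\Delta/4$. So more than $\Delta/4$ vertices reveal $w$.

Sample each vertex as a pivot with probability $\Theta(\log n/\Delta)$. W.h.p. there are $\tilde O(n/\Delta)$ pivots, and every vertex of degree greater than $\Delta/2$ is revealed by one of them. In $\tilde O(n\Delta)$ time, assign each such vertex to one pivot that reveals it.

Apply Lemma 3.2 in $H'$ to each pivot and its assigned set, and remove the resulting cliques in any order. The sets are disjoint, so this takes $n^{2+o(1)}$ time. Removing vertices only shrinks boundaries, so their total size is $\tilde O(n/\Delta)\cdot\tilde O(n\sqrt{n/\Delta})$. ∎

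### 3.2 Partitioning the Vertices of One Pivot

The following lemma is the core of the proof.

**Lemma 3.3 (Transversal lemma).** *Let $H$ have at most $n$ vertices and clique number at most $s$, and let $V(H)$ be partitioned into $k$ cliques, called parts. Let $(K_j)_{j\in J}$ be cliques of $H$, each meeting every part in at most one vertex. If every vertex lies in $K_j$ for at most $\lambda$ indices $j$, then*
$$\sum_{j:\ |K_j|\ge4L}|K_j|^3=O(L^9k^2s\lambda).$$

**Proof of Lemma 3.2 using Lemma 3.3.** It suffices to cover half of $W$ within the stated bounds, since we can then repeat $O(\log n)$ times on the uncovered vertices.

Apply Lemma 2.3 to $H[W]$ with $s=n,n/2,\dots$ until no vertex remains. This splits $W$ into $O(\log n)$ *layers*. The layer with parameter $s$ has clique number at most $s$ and is partitioned into cliques of size at least $s/2^{12}$. We cover half of each non-empty layer.

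Fix a layer with parameter $s$, with $D$ vertices and $k$ cliques. Then $ks\le2^{12}D$. Call the vertices outside $N[u]$ *external*. By Observation 2.1(a), the neighbors of an external vertex in $W$ form a clique, so it has at most $s$ neighbors in the layer. Every vertex of the layer has at least $\Delta/4$ external neighbors. Thus $D\Delta/4\le ns$, which gives
$$k\le 2^{14}\,n/\Delta. \tag{1}$$

Let $\lambda=\lceil CL^5n\sqrt k/D\rceil$ for a large constant $C$. We process each clique $X$ of the layer separately.

> Scan the vertices $x\in X$ in any order. If $x$ has at least $\lambda$ external neighbors not claimed by earlier vertices of $X$, then $x$ *claims* $\lambda$ of them and is *busy*. Otherwise $x$ is *idle*. Output the idle vertices of $X$ as one clique.

This takes $O(\Delta)$ time per vertex.

**The boundaries are small.** Consider an external neighbor of an idle vertex $x\in X$. Either a busy vertex of $X$ claimed it, or it was one of the fewer than $\lambda$ unclaimed external neighbors of $x$ when $x$ was scanned. So the idle vertices of $X$ have at most $\lambda|X|$ external neighbors altogether. They have at most $\Delta+1$ other neighbors. By (1), the total boundary size over the layer is at most
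$$\lambda D+k(\Delta+1)=\tilde O\big(n\sqrt{n/\Delta}\big).$$

**At most half of the vertices are busy.** For an external vertex $v$, let $K_v$ be the set of vertices of the layer that claimed $v$. It is a clique, and it meets each $X$ at most once. Each busy vertex lies in exactly $\lambda$ of these sets, and each idle vertex lies in none. Lemma 3.3, applied to the layer, and Hölder's inequality give
$$\lambda\cdot\#\text{busy}=\sum_v|K_v|\le4Ln+O\big((n^2L^9k^2s\lambda)^{1/3}\big).$$

Put $\Lambda=\lambda D$. We have $k^2s\lambda\le2^{12}k\Lambda$ and $n^2k\le\Lambda^2/(C^2L^{10})$. The right-hand side is therefore at most $4\Lambda/C+O(\Lambda/C^{2/3})$. For large $C$ this is at most $\Lambda/2$, so at most $D/2$ vertices are busy. ∎

### 3.3 The Transversal Lemma

We now prove Lemma 3.3. Whenever vertices $x$ and $y$ are under discussion, $X$ and $Y$ denote their parts.

**Boxes.** For an edge $xy$ between different parts, let
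$$a(x,y)=\lfloor\log|N_X(y)|\rfloor\in\{0,\dots,L-1\}.$$
For distinct parts $X,Y$, the sets $N_X(y)$ with $y\in Y$ form a chain, by Observation 2.1(b). Let $A(X,Y,i)$ be the largest of them that has fewer than $2^{i+1}$ elements, if there is one. The *box* of the edge $xy$ is the pair
$$A=A(X,Y,a(x,y)),\qquad A'=A(Y,X,a(y,x)).$$
Thus $x\in N_X(y)\subseteq A$ and $|A|<2^{a(x,y)+1}$. The symmetric statements hold for $A'$.

Fix a power of two $p_0$, and consider only the cliques $K_j$ whose size lies in $[p_0,2p_0)$ and is at least $4L$. Put $z=2^{28}L^6s/p_0$. An edge with box $(A,A')$ is:

- *small* if $\min(|A|,|A'|)\le z$;
- *sparse* if it is not small and at most $1/8$ of the pairs in $A\times A'$ are edges;
- *dense* otherwise.

A third vertex $w$ of $K_j$ *covers* the edge $xy$ of $K_j$ if $a(x,w)\ge a(x,y)$ and $a(y,w)\ge a(y,x)$. We then call $(j,xy,w)$ a *covering triple*.

**Claim 3.4.** *If $|K_j|=p$, then at least $p^3/(16L)$ covering triples have index $j$.*

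**Claim 3.5.** *If $|K_j|=p$, then $K_j$ has at most $p^2/(32L)$ dense edges.*

**Claim 3.6.** *In total, $O(L^7k^2s\lambda)$ covering triples have a small or sparse edge.*

**Proof of Lemma 3.3 using Claims 3.4–3.6.** By the first two claims, $K_j$ contributes at least $|K_j|^3/(32L)$ covering triples with a small or sparse edge. By the third, $\sum_j|K_j|^3=O(L^8k^2s\lambda)$ over the cliques under consideration. Summing over the at most $L$ values of $p_0$ proves the lemma. ∎

**Proof of Claim 3.4.** Suppose that distinct $x,y,w\in K_j$ have a tie $a(x,y)=a(x,w)$. If $a(y,w)\ge a(y,x)$, then $w$ covers $xy$. If $a(w,y)\ge a(w,x)$, then $y$ covers $xw$. If neither holds, then $x$ covers $yw$. So every three-element set with a tie yields a covering triple.

The function $a(x,\cdot)$ takes at most $L$ values. By convexity and $p\ge4L$, each $x$ has at least
$$\frac{(p-1)(p-1-L)}{2L}\ge\frac{3p^2}{16L}$$
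tied pairs. Sum over $x$, and note that each three-element set is counted at most three times. ∎

**Proof of Claim 3.5.** We first show that if $xy$ is dense, then more than $1/8$ of the pairs in $N_X(y)\times N_Y(x)$ are edges. Take $x_1\in N_X(y)$ and $x_2\in X\setminus N_X(y)$. The sets $N_Y(x_1)$ and $N_Y(x_2)$ are nested, and only the first contains $y$. Hence $N_Y(x_1)\supseteq N_Y(x_2)$. So shrinking $A$ to $N_X(y)$ cannot lower the edge density to any subset of $Y$. The same argument lets us shrink $A'$ to $N_Y(x)$.

Suppose that the claim fails, and orient the dense edges of $K_j$ arbitrarily. For some $i$ and $i'$, at least $p^2/(32L^3)$ of these arcs $(x,y)$ have $a(x,y)=i$ and $a(y,x)=i'$. Call them *chosen*, and put $r=2^{\min(i,i')}$. Dense edges are not small, so $r>z/2$.

For a fixed $x\in K_j$, the sets $N_X(y)$ with $y\in K_j\setminus\{x\}$ form a chain, because $K_j$ is a clique. For each tail $x$ of a chosen arc, let $A_x$ be the largest set $N_X(y)$ over the chosen arcs $(x,y)$. For each head $y$, let $A'_y$ be the largest set $N_Y(x)$ over the chosen arcs $(x,y)$.

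For a chosen arc $(x,y)$, the set $N_X(y)$ is more than half of $A_x$, and $N_Y(x)$ is more than half of $A'_y$. So more than $1/32$ of the pairs in $A_x\times A'_y$ are edges.

Replace every $A_x$ and every $A'_y$ by an independent, uniformly random $r$-element subset. The union of these subsets has at most $2pr$ vertices. Distinct chosen arcs join distinct pairs of parts, so in expectation the union spans at least $p^2r^2/(2^{10}L^3)$ edges. Fix an outcome with this many edges. It has an induced subgraph of minimum degree at least $pr/(2^{11}L^3)$. By Lemma 2.2, $H$ has a clique of size at least
$$\frac{(pr)^2}{2^{22}L^6\cdot16pr}=\frac{pr}{2^{26}L^6}>\frac{p_0z}{2^{27}L^6}=2s,$$
a contradiction. ∎

**Proof of Claim 3.6.** For a small edge, name its endpoints so that $|A|\le z$. There are at most $k^2L$ choices for $(X,Y,a(x,y))$, then at most $z$ for $x\in A$, and then at most $\lambda$ for $j$. These determine $y$, and there are fewer than $2p_0$ choices for $w$. This gives at most $2k^2Lz\lambda p_0=O(L^7k^2s\lambda)$ triples.

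For a sparse edge, there are at most $k^2L^2$ choices for $(X,Y,a(x,y),a(y,x))$, and they determine the box $(A,A')$. Let $w$ cover $xy$. The sets $N_X(w)$ and $N_X(y)$ are nested. The smaller one lies in $A$ and has at least $2^{a(x,y)}$ elements. So $w$ is adjacent to more than half of $A$, and likewise to more than half of $A'$.

Since the edge is sparse, $w$ is a common neighbor of more than $(1/4-1/8)|A||A'|$ non-adjacent pairs in $A\times A'$. Each non-adjacent pair has at most $s$ common neighbors, by Observation 2.1(a). Hence there are fewer than $8s$ choices for $w$. There are then at most $\lambda$ choices for $j$, which determines $x$ and $y$. This gives at most $8L^2k^2s\lambda$ triples. ∎

## 4 Detecting Induced 4-Cycles Along a Peeling Sequence

This section proves Theorem 1.3. The graph $G$ is now arbitrary. We allow empty cliques in a peeling sequence, so that it restricts to any induced subgraph. Restriction preserves the bounds (P1)–(P3).

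**Definitions.** Write $\operatorname{ind}(v)=i$ for $v\in Z_i$. Let $\ell_i(v)=|N_{Z_i}(v)|$ if $\operatorname{ind}(v)>i$, and $\ell_i(v)=0$ otherwise. For a pair $e=\{b,d\}$ of distinct vertices, put
$$\operatorname{ind}(e)=\min(\operatorname{ind}(b),\operatorname{ind}(d)),\qquad m_i(e)=\min(\ell_i(b),\ell_i(d)).$$
Thus $m_i(e)=0$ unless $i<\operatorname{ind}(e)$. Let $t_i(e)$ be the number of common neighbors of $b$ and $d$ whose index is greater than $i$, and let $T(e)=t_{\operatorname{ind}(e)}(e)$. Define
$$\Phi=\sum_{e\notin E(G)}\binom{T(e)}2,\qquad\Psi=\sum_i\sum_{e\in E(G)}m_i(e)\,t_i(e).$$

The sequence is *consistent* if $N_{Z_i}(b)$ and $N_{Z_i}(c)$ are nested for every $i$ and every edge $bc$ of $G_{i+1}$. By Observation 2.1(b), this always holds in a $C_4$-free graph.

**Lemma 4.1.** *If the sequence is consistent, then $\Phi-\Psi$ is congruent modulo 3 to the number of induced 4-cycles.*

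**Lemma 4.2.** *There is a randomized algorithm that runs in $\tilde O(n^2+\sum_i|B_i|\Delta_i)$ time and either correctly reports that $G$ is not $C_4$-free, or declares the sequence consistent and returns $T(e)$ for every non-edge $e$. W.h.p. it does not return a false declaration or a wrong value.*

**Lemma 4.3.** *Given a consistent sequence and $T(e)$ for every non-edge $e$, we can compute $\Psi\bmod3$. On a cheap sequence this takes $\tilde O(n^{2.2})$ time.*

**Proof of Theorem 1.3 using Lemmas 4.1–4.3.**

> **Algorithm Detect.** Repeat $O(\log n)$ times:
> 1. Keep each vertex independently with probability $1/2$, and restrict the graph and the sequence to the kept vertices.
> 2. Apply Lemma 4.2. If it reports an induced 4-cycle, output **Yes**.
> 3. Compute $\Phi$ and $\Psi$ modulo 3. If they differ, output **Yes**.
>
> If no round outputs **Yes**, output **No**.

The time bound is immediate. If $G$ is $C_4$-free, then w.h.p. the output is **No**.

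Otherwise, fix an induced 4-cycle and condition on the choices for all other vertices. The number of surviving induced 4-cycles is a multilinear polynomial in the four remaining indicator variables, and its degree-4 coefficient is 1. It is therefore nonzero modulo 3 on at least one of the 16 assignments. So the count is nonzero modulo 3 with probability at least $1/16$ in each round, and w.h.p. some round outputs **Yes**. ∎

### 4.1 Counting Modulo 3

**Proof of Lemma 4.1.** Consider tuples $(a,\{b,d\},c)$ of four distinct vertices such that $b,d\in N(a)\cap N(c)$ and $a$ has strictly smaller index than each of the other three. Let $N_0$ count those in which neither $ac$ nor $bd$ is an edge. Let $N_1$ count those in which only $bd$ is an edge, and let $N_2$ count those in which both are edges.

The endpoints of a non-edge lie in different cliques, so $\Phi=N_0+N_1$. For an edge $e=bd$ of $G_{i+1}$, consistency gives exactly $m_i(e)$ choices for $a\in Z_i$, and there are $t_i(e)$ choices for $c$. Hence $\Psi=N_1+N_2$.

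Each 4-clique with a unique vertex of least index contributes three tuples to $N_2$, and other 4-cliques contribute none. So $3\mid N_2$.

Finally, $N_0$ counts the induced 4-cycles with a unique vertex of least index. Every induced 4-cycle has this property. Otherwise, exactly two of its vertices would lie in the clique $Z_i$ of least index. The other two would form an edge of $G_{i+1}$ whose neighborhoods in $Z_i$ are not nested. ∎

### 4.2 Processing the Non-Edges

**Proof of Lemma 4.2.** Sort all adjacency lists by decreasing index. Fix $i$, and write $Z=Z_i$ and $\ell=\ell_i$. Order $Z$ arbitrarily. For every vertex of $G_{i+1}$, store its number of neighbors in each prefix of $Z$. This takes $O(n|Z|)$ time.

For each vertex $c$ of $G_{i+1}$, let
$$U(c)=\{b\in B_i\cap N(c):\ \ell(b)\ge\ell(c)\}.$$
All these lists can be built in $O(n+|B_i|\Delta_i)$ time, and their total length is at most $|B_i|\Delta_i$. For each $c$, we compute a vector $\tau_c\in\mathbb Z^Z$ that vanishes on $N_Z(c)$ and is meant to satisfy
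$$\sum_{b\in U(c)}\mathbf 1_{N_Z(b)}=|U(c)|\cdot\mathbf 1_{N_Z(c)}+\tau_c. \tag{2}$$

**Computing $\tau_c$ when $G$ is $C_4$-free.** Here every $b\in U(c)$ has $N_Z(b)\supseteq N_Z(c)$. Call $N_Z(b)\setminus N_Z(c)$ the *petal* of $b$. We need to count the petals containing each $a\in Z$. The petal of $b$ has size $\ell(b)-\ell(c)$. Binary search on the differences of prefix counts finds its $j$-th element in $O(\log n)$ time.

Any two petals are disjoint or nested. Indeed, if the petals of $b$ and $b'$ share a vertex $a$, then $b$ and $b'$ are common neighbors of the non-adjacent pair $a,c$. So they are adjacent, and Observation 2.1(b) applies.

For each $j$, process the petals with size in $[2^j,2^{j+1})$ in order of decreasing size, starting with all of $Z$ unlabelled. Look at the first element of the current petal.

- If it is unlabelled, the petal becomes the *leader* of a new group. List its elements and label them with this group.
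- If it is labelled, the petal joins the group with that label.

Since petals are disjoint or nested, the leaders are pairwise disjoint and each petal lies inside its leader. Every petal is more than half of its leader. So any two petals of a group intersect, and the group is a decreasing chain. For each element of a leader, binary search on the chain counts the petals of the group that contain it. Summing over $j$ gives $\tau_c$ in $O((|U(c)|+|Z|)\log^2n)$ time.

**Verification.** On an arbitrary graph, run the same procedure under the same time limit. If it fails to return a vector in $\{0,\dots,n\}^Z$ that vanishes on $N_Z(c)$, then $G$ is not $C_4$-free.

Otherwise, test (2) by taking inner products with $O(\log n)$ random vectors in $\{0,1\}^Z$. The inner products with the vectors $\mathbf 1_{N_Z(v)}$ are computed once for each $i$, in $\tilde O(n|Z|)$ time. A failed test again proves that $G$ is not $C_4$-free. A false identity passes all tests with polynomially small probability.

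Suppose that (2) holds for all $i$ and $c$. Its coordinates in $N_Z(c)$ show that $N_Z(b)\supseteq N_Z(c)$ for every $b\in U(c)$. This covers every edge of $G_{i+1}$ with an endpoint in $B_i$, so the sequence is consistent. Consequently, a neighbor $b\notin U(c)$ of $c$ in $G_{i+1}$ has $N_Z(b)\subseteq N_Z(c)$. Hence $T(\{a,c\})=\tau_c(a)$ for every $a\in Z\setminus N(c)$.

Summing the running times over all $i$ and $c$ gives the stated bound. ∎

### 4.3 Processing the Edges

**Proof of Lemma 4.3.** For any pair $e$, let $m(e)=\sum_im_i(e)$. Let $t^*(e)$ be the number of common neighbors of its endpoints whose index is at least $\operatorname{ind}(e)$. If $e$ is an edge and $i<\operatorname{ind}(e)$, then consistency gives
$$t_i(e)=\sum_{j>i}m_j(e)+t^*(e).$$
Therefore $\Psi=\Psi_1+\Psi_2+\Psi_3-\Psi_4$, where
$$\Psi_1=\sum_{e\in E(G)}\ \sum_{i<j}m_i(e)\,m_j(e),\qquad \Psi_2=\sum_{e\in E(G),\ \operatorname{ind}(e)>h}m(e)\,t^*(e),$$
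$$\Psi_3=\sum_{\text{pairs }e,\ \operatorname{ind}(e)\le h}m(e)\,t^*(e),\qquad \Psi_4=\sum_{e\notin E(G),\ \operatorname{ind}(e)\le h}m(e)\,t^*(e).$$

**Computing $\Psi_1$.** The edges with $m_i(e)>0$ can be listed in $O(n+|B_i|\Delta_i)$ time. Keeping a running sum for each edge gives $\Psi_1$, and also $m(e)$ for every edge. By (P1), this takes $\tilde O(n^{2.2})$ time.

**Computing $\Psi_2$.** The values $t^*(e)$ in this sum count only triangles of $G_{h+1}$, so it suffices to list those triangles. Consider the ones whose least index is $i>h$.

- Those with one vertex in $Z_i$ consist of an edge $bc$ with $m_i(bc)>0$ and an element of the smaller of $N_{Z_i}(b)$ and $N_{Z_i}(c)$.
- Those with two vertices in $Z_i$ consist of a vertex $b\in B_i$ and a pair from $N_{Z_i}(b)$.
- The rest are the triples of $Z_i$.

By (P1) and (P3), listing them takes $\tilde O(n^{2.2})$ time.

**Computing $\Psi_3$.** For $S\subseteq B_i$, let $\sigma_i(S)$ be the sum of $m_i(e)$ over all pairs $e\subseteq S$. If the values of $\ell_i$ on $S$ are $x_1\ge x_2\ge\cdots$, then $\sigma_i(S)=\sum_j(j-1)x_j$. So sorting computes it.

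For a vertex $c$ of $G_{i+1}$, let $S_{i,c}=N(c)\cap B_i$. Let $S'_{i,c}$ consist of the members of $S_{i,c}$ whose index is greater than $\min(h,\operatorname{ind}(c))$. Expanding $m(e)$ over $i$, and $t^*(e)$ over the common neighbors $c$, gives
$$\Psi_3=\sum_i\ \sum_{c\in V(G_{i+1})}\big(\sigma_i(S_{i,c})-\sigma_i(S'_{i,c})\big).$$
Since $\sum_c|S_{i,c}|\le|B_i|\Delta_i$, this takes $\tilde O(n^{2.2})$ time by (P1).

**Computing $\Psi_4$ modulo 3.** Let $e=\{a,c\}$ be a non-edge with $i=\operatorname{ind}(a)<\operatorname{ind}(c)$. As $Z_i$ is a clique, $t^*(e)=T(e)+\ell_i(c)$, which is known. Also, $m(e)=\sum_{j\le h}m_j(e)$ whenever $\operatorname{ind}(e)\le h$. It remains to compute this last sum modulo 3 for all pairs.

For each $i\le h$, sort $B_i$ by decreasing $\ell_i$ and cut it into consecutive blocks of size $g=\lceil n^{0.65}\rceil$. The last block may be smaller. Add the contributions of pairs within a block directly. By (P2), this takes $O(g\sum_{i\le h}|B_i|)=\tilde O(n^{2.2})$ time.

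For pairs in different blocks, define matrices $M_1$ and $M_2$. They have one inner index $(i,j)$ for each block $j\ge2$ of each $B_i$ with $i\le h$:
$$M_1[b,(i,j)]=\ell_i(b)\cdot\mathbf 1[\,b\text{ is in block }j\text{ of }B_i\,],$$
$$M_2[(i,j),d]=\mathbf 1[\,d\text{ is in a block of }B_i\text{ before block }j\,].$$
The remaining contribution to the pair $\{b,d\}$ is $(M_1M_2)[b,d]+(M_1M_2)[d,b]$. The inner dimension is at most $\sum_{i\le h}|B_i|/g=\tilde O(n^{0.9})$. By Theorem 2.4, the product over $\mathbb F_3$ takes $O(n^{2.18})$ time. ∎

## A Missing Proofs

**Proof of Lemma 2.2.** Let $w$ have degree $\delta$. If some $x\notin N[w]$ has at least $\delta^2/(8D)$ neighbors in $N(w)$, they form the required clique.

Otherwise, at most $\delta^2/8$ edges leave $N[w]$. So at most $\delta/2$ vertices of $N(w)$ have more than $\delta/4$ neighbors outside $N[w]$. The other vertices of $N(w)$ form a set $Y$ with $|Y|\ge\delta/2$, and each has at least $3\delta/4$ neighbors in $N[w]$. If $Y$ is a clique, output it. If not, two non-adjacent vertices of $Y$ have at least $3\delta/2-(\delta-1)>\delta/2$ common neighbors, and we output those. In both cases the size is at least $\delta/2\ge\delta^2/(8D)$.

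For the last statement, every induced subgraph has minimum degree at most $\sqrt{8Ds}$. So we may repeatedly remove a vertex of minimum degree. ∎

The second proof uses Farber's theorem that a $C_4$-free graph on $D$ vertices has $O(D^2)$ maximal cliques [Far89].

**Proof of Lemma 2.3.** If $s\le2^{12}$, output all vertices as singletons. Otherwise, let $R=\lceil\log\log n\rceil$ and build a tree of vertex sets with root $V(H)$.

A node $U$ with $|U|\le18s$ is a leaf. At any other node, use Lemma 2.2 to order $U$ so that each vertex has at most $\sqrt{8|U|s}$ later neighbors. Sample each vertex of $U$ with probability $\min(1,CR\log n/s)$, for a large constant $C$. Each sampled vertex, together with its later neighbors in $U$, forms a child. A child has at most $1+\sqrt{8|U|s}\le3\sqrt{|U|s}$ vertices.

**Size of the tree.** From a node to its child, the quantity $|U|/(9s)$ drops to at most its square root. So the depth is at most $R$. By the Chernoff bound, w.h.p. every node $U$ has $O(|U|R\log n/s)$ children. Hence the sum of $|U|^2$ grows by a factor of $O(R\log n)$ per level, and over the whole tree it is $D^2n^{o(1)}$. The work at a node is $O(|U|^2)$.

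**Large cliques reach a leaf.** Fix a maximal clique $M$ with $|M|>s/2$. Suppose that an internal node $U$ misses at most $s/8$ vertices of $M$. W.h.p. one of the first $\lceil s/(8R)\rceil$ vertices of $M\cap U$ is sampled. Its child misses fewer than $s/(8R)$ additional vertices of $M$. Starting at the root, we thus reach a leaf that misses at most $s/8$ vertices of $M$. By Farber's theorem and a union bound, w.h.p. this holds for all such $M$.

**Extracting the cliques.** Process the leaves one by one. While the undeleted vertices of the current leaf contain an induced subgraph of minimum degree at least $s/4$, apply Lemma 2.2 to that subgraph. This gives a clique of size at least
$$\frac{(s/4)^2}{8\cdot18s}\ge\frac{s}{2^{12}},$$
which we output and delete from $H$. Each leaf $U$ needs $O(1)$ extractions, each taking $O(|U|^2)$ time.

At the end, every undeleted clique inside a leaf has fewer than $s/4+1$ vertices. So every maximal clique $M$ with $|M|>s/2$ retains at most $s/8+s/4+1\le s/2$ vertices. ∎
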